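\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introtheorem}{Theorem}
\newtheorem{introquestion}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Citation}[theorem]{Citation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{introexample}{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{A Higman embedding theorem for solvable groups of type $F_n$}
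\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 2$ we prove that a finitely generated group embeds in a solvable group of type $F_n$ if and only if it is solvable and recursively presented.
In fact, a single solvable group of type $F_n$ and derived length at most $\ell+6$ contains all such groups of derived length at most $\ell$.
By a theorem of Kropholler, the statement fails for $n=\infty$.
In the course of the proof we show that certain groups of functions on a Boolean cube are highly generated by the functions of few variables.
We use this twice: to construct a solvable group of type $F_n$ that contains a large split extension of itself, and to compress the configuration spaces of counter machines into finite complexes.
\end{abstract}

\maketitle

\section*{Introduction}

Type $F_n$, the existence of a classifying space with only finitely many cells of dimension at most $n$, continues the sequence of conditions that starts with finite generation and finite presentability.
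Among solvable groups these conditions are all different.
By work of Bieri~\cite{Bie} and Abels--Brown~\cite{AB}, Abels' group $A_{n+2}(\Z[1/p])$ of triangular matrices is of type $F_n$ and not of type $F_{n+1}$.
Many further examples come from the $\Sigma$-invariants of $S$-arithmetic Borel groups, which were studied by Bux~\cite{Bux} and Schesler~\cite{Sch}.
All of these groups are linear and nilpotent-by-abelian.
At the end of the sequence the structure is known to be very restricted: Kropholler~\cite{Kro} proved that solvable groups of type $F_\infty$ have finite virtual cohomological dimension.
In particular, they cannot contain $\Z\wr\Z$.
This leads to the following question.

\begin{introquestion}\label{que:main}
Which finitely generated groups are subgroups of solvable groups of type $F_n$?
\end{introquestion}

For $n\geq 2$ such a group must be solvable and recursively presented.
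Baumslag~\cite{Bau} and Remeslennikov~\cite{Rem} embedded every finitely generated metabelian group in a finitely presented one, and Thomson~\cite{Thm} did the same for solvable linear groups.
Kochloukova and da Silva~\cite{KS} improved the metabelian result to the homological property $FP_n$.
For free solvable groups of derived length $3$ and $n=2$, Question~\ref{que:main} was posed by Baumslag and Remeslennikov~\cite[(S8)]{BMS}.
For $n\geq 3$ we know of no earlier result that covers these groups.
We answer the question for all $n$.

\begin{introtheorem}\label{thm:A}
Let $n\geq 2$ and $\ell\geq 0$.
There is a solvable group $\mathcal U_{n,\ell}$ of type $F_n$ and of derived length at most $\ell+6$ that contains every finitely generated, recursively presented solvable group of derived length at most $\ell$.

In particular, a finitely generated group embeds in a solvable group of type $F_n$ if and only if it is solvable and recursively presented.
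\end{introtheorem}

Thus the restrictions that Kropholler's theorem puts on subgroups appear at no finite stage, even if the derived length is bounded independently of $n$.
Here are some special cases.

\begin{introexample}
Every free solvable group of finite rank, every iterated wreath product of cyclic groups, and every finitely generated solvable linear group embeds in a solvable group of type $F_n$.
\end{introexample}

\begin{introexample}
The group $\mathcal U_{n,3}$ contains Kharlampovich's group~\cite{Kha}, so its word problem is unsolvable.
It also contains $\Q$ and $\Q/\Z$, since these lie in recursively presented central quotients of Hall's group~\cite{Hal}.
\end{introexample}

\begin{introexample}
Type $F_{n+1}$ passes to retracts.
Hence $\mathcal U_{n,\ell}\times A_{n+2}(\Z[1/p])$ is a solvable overgroup that is of type $F_n$ and not of type $F_{n+1}$.
\end{introexample}

\subsection*{Extensions by modules}

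The Magnus embedding reduces Theorem~\ref{thm:A} to the next result, in which $P'$ need not be solvable.
We call a module over a finitely presented group \emph{recursively presented} if it has a presentation with countably many generators and a recursively enumerable set of relations.

\begin{introtheorem}\label{thm:B}
For every $n\geq 2$ there is a solvable group $S_n$ of derived length at most $6$ with the following property.
Let $P'$ be a group of type $F_n$ and let $M$ be a recursively presented $\Z P'$-module.
Then $M\rtimes P'$ embeds in a group of type $F_n$ that has an abelian normal subgroup with quotient $P'\times S_n$.
\end{introtheorem}

Without the requirement of solvability, Higman's theorem~\cite{Hig} was recently extended to type $F_n$ by Bartholdi and Mikhailov~\cite{BM} and to type $F_\infty$ by OpenAI~\cite{OAI}.
From these papers, and from Fournier-Facio and Zaremsky~\cite{FFZ}, we take the outer strategy.
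One looks for an injective endomorphism of a universal group that factors through something finite, and passes to the ascending HNN extension.
The overgroups in those papers are far from solvable, and we do not use their results.

\subsection*{Factoring through finite complexes}

Our endomorphism comes from the following geometric statement.

\begin{introtheorem}\label{thm:C}
Let $n\geq 2$ and let $P=P'\times P_0\times\dots\times P_n$ be of type $F_n$.
Suppose that each $P_b$ acts on a group $L_b$ that contains all finite direct powers of $\Z\wr\Z^{2n^2}$, and put $H=P'\times\prod_{b}(L_b\rtimes P_b)$.
Then every recursively presented $\Z P$-module $U$ embeds in a $\Z H$-module $U^+$ in such a way that the restriction of
\[
B(U\rtimes P)\rightarrow B(U^+\rtimes H)
\]
to the $n$-skeleton factors, up to homotopy, through a finite connected complex.
\end{introtheorem}

To get back from $H$ to $P$ we construct a solvable group $P_*$ of type $F_n$ that contains a subgroup of the form $L\rtimes P_*$, with $L$ as in Theorem~\ref{thm:C}.
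Both this construction and Theorem~\ref{thm:C} rest on Theorem~\ref{thm:cube}, a result on higher generation by subgroups in the sense of Abels and Holz~\cite{AH}.
The groups in it are a variant of the cube groups of Host and Kra~\cite{HK}.
Its proof compares two commuting copies of a group with their diagonal, an idea of Baumslag, Dyer and Heller~\cite{BDH} that also drives~\cite{BM,OAI}.
The use of counter machines in solvable groups goes back to Kharlampovich~\cite{Kha}.

\subsection*{Organization of the paper}
Section~\ref{sec:top} collects the topological background.
In Section~\ref{sec:local} we introduce local cubes of groups and extend Baumslag's embedding trick to functors.
Section~\ref{sec:poly} contains the result on higher generation, which we use in Section~\ref{sec:base} to construct $P_*$.
Sections~\ref{sec:approx} and~\ref{sec:machines} provide the two halves of the proof of Theorem~\ref{thm:C}, and Section~\ref{sec:geom} combines them.
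Theorems~\ref{thm:B} and~\ref{thm:A} are proved in Section~\ref{sec:final}.

\section{Background on homotopy colimits}\label{sec:top}

We fix $n\geq 2$ for the whole paper.
Spaces are CW complexes, and maps are replaced by cellular inclusions when needed.
We write $\abs{\cC}$ for the nerve of a category and $BG$ for the nerve of a group.
When we say that $\pi_m(Y,X)$ is \emph{generated} by certain elements, we allow the action of $\pi_1(X)$.
We use the following standard facts, see~\cite{BK,Tho,WZZ}.

\begin{enumerate}
\item[(H1)] Let $(X_j)$ be an increasing family of subcomplexes indexed by a finite poset. If for each cell of the union there is a least $X_j$ containing it, then $\hocolim X_j\rightarrow\bigcup X_j$ is a homotopy equivalence.
\item[(H2)] A homotopy colimit over a poset $\cJ$ may be computed over a subposet $\cJ'$ if $\{j'\in\cJ'\mid j'\geq j\}$ is contractible for all $j\in\cJ$.
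\item[(H3)] The homotopy colimit of the nerves of a diagram of categories is naturally equivalent to the nerve of its Grothendieck construction. For a diagram of groups $(G_\sigma)$ the latter has the morphisms $(\alpha,g)$ with $\alpha\colon\sigma\rightarrow\tau$ and $g\in G_\tau$, and $(\alpha',g')(\alpha,g)=(\alpha'\alpha,g'\alpha'_*(g))$.
\item[(H4)] The Borel construction for a group action on a pair does not change the relative homotopy groups.
\item[(H5)] Up to homotopy equivalence, having a finite $n$-skeleton is preserved by homotopy colimits over categories with finite nerve.
\end{enumerate}

\begin{lemma}\label{lem:hocolim}
Let $m\geq 2$ and let $(Y_j,X_j)$ be a diagram of $(m-1)$-connected pairs of connected complexes over a finite connected poset.
Then the pair $(Y,X)$ of homotopy colimits is $(m-1)$-connected, and $\pi_m(Y,X)$ is generated by the images of the groups $\pi_m(Y_j,X_j)$.
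\end{lemma}
\begin{proof}
We get $Y$ from $X$ by attaching a pair $(Y_j,X_j)\times(\Delta^i,\partial\Delta^i)$ for each $i$-simplex of the nerve.
Up to homotopy, such a pair only has relative cells of dimension at least $m+i$.
\end{proof}

\begin{definition}
A sequence $X_0\subseteq X_1\subseteq\cdots$ is \emph{essentially $n$-finite} if for every $s$ there is an $s'\geq s$ such that the inclusion $X_s^{(n)}\rightarrow X_{s'}$ is homotopic to a map into a finite subcomplex.
\end{definition}

This property is invariant under levelwise homotopy equivalences of sequences.

\begin{lemma}\label{lem:essential}
A homotopy colimit of essentially $n$-finite sequences over a category with finite nerve is essentially $n$-finite.
\end{lemma}
\begin{proof}
The property is preserved by products with finite complexes.
By induction over the simplices of the nerve it is therefore enough to treat a double mapping cylinder $Z_s=X'_s\cup(X_s\times[0,1])\cup X''_s$.

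Choose a cellular homotopy $h$ in some $X_{s'}$ that moves $X_s^{(n)}$ into a finite complex $C\subseteq X_{s'}^{(n)}$.
For $x\in X_s^{(n-1)}$ we deform the segment $\{x\}\times[0,1]$ to the path that follows $h(x,\cdot)$ in $X'_{s'}$, crosses $C\times[0,1]$, and follows $h(x,\cdot)$ backwards in $X''_{s'}$.
This moves $Z_s^{(n)}$ into the union of $C\times[0,1]$ and the $n$-skeleta of $X'_{s'}$ and $X''_{s'}$.
After increasing $s'$ we can move these two skeleta into finite subcomplexes.
Any extension of this homotopy over the compact set $C\times[0,1]$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:torus}
Let $Y$ be the $n$-skeleton of a classifying space $B$ of $\Gamma$, let $f\colon Y\rightarrow X$ be a map to a finite connected complex, and let $\theta\colon\pi_1(X)\rightarrow\Gamma$ be a homomorphism.
If $\eta=\theta\circ f_*$ is injective, then the ascending HNN extension of $\Gamma$ along $\eta$ is of type $F_n$.
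\end{lemma}
\begin{proof}
The complex $X^+=X\cup_f B$ has finite $n$-skeleton and the same fundamental group as $X$.
So $\eta$ is induced by a composition $B\rightarrow X^+\rightarrow B$, whose mapping torus is a classifying space of the HNN extension.
By Mather's trick~\cite{Mat} it is homotopy equivalent to the mapping torus of $X^+\rightarrow B\rightarrow X^+$, which has finite $n$-skeleton.
\end{proof}

\section{Local cubes of groups}\label{sec:local}

\subsection{Basic properties}

\begin{definition}
A \emph{cube of groups} over a finite set $I$ is a family of subgroups $G_J\leq G_I$, $J\subseteq I$, with $G_J\cap G_{J'}=G_{J\cap J'}$.
We put
\[
\partial BG_J=\bigcup_{J'\subsetneq J}BG_{J'},\qquad B_kG_J=\bigcup_{J'\subseteq J,\ \abs{J'}\leq k}BG_{J'}.
\]
The cube is \emph{$(m,k)$-local} if $(BG_J,\partial BG_J)$ is $m$-connected whenever $\abs J>k$.
\end{definition}

Let $B_kG_J\subseteq Z\subseteq Z'\subseteq BG_J$ be unions of complexes $BG_{J'}$.
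In an $(m,k)$-local cube the pair $(Z',Z)$ is $m$-connected, as one sees by attaching the missing complexes in the order of increasing $\abs{J'}$.
Conversely, if all pairs $(BG_J,B_kG_J)$ are $m$-connected, then induction on $\abs J$ shows that the cube is $(m,k)$-local.

\begin{lemma}\label{lem:easy}
\begin{enumerate}
\item If $\Lambda$ acts on $G_I$ and preserves each $G_J$, then $(G_J\rtimes\Lambda)_J$ is $(m,k)$-local if and only if $(G_J)_J$ is.
\item For any groups $A_S$, the cube $G_J=\prod_{S\subseteq J,\,\abs S\leq d}A_S$ is $(m,md)$-local.
\end{enumerate}
\end{lemma}
\begin{proof}
The first claim is (H4).
For the second, a cell of $\prod BA_S$ of dimension at most $m$ has at most $m$ factors other than the base point.
\end{proof}

The next lemma is an analogue for cubes of the split case of Kuckuck's results on fibre products~\cite{Kuc}.

\begin{lemma}\label{lem:semidirect}
Let $m\geq2$ and let $G_J=N_J\rtimes H_J$ be a cube over $I$, where $(N_J)$ and $(H_J)$ are $(m-1,k)$-local cubes and $\abs I>2k$.
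Then $(BG_I,\partial BG_I)$ is $(m-1)$-connected, and its $m$th homotopy group is generated by the images of $\pi_m(BN_I,B_kN_I)$ and $\pi_m(BH_I,B_kH_I)$.
\end{lemma}
\begin{proof}
For $I'\subseteq I$ let $J,J'$ range independently over the subsets of $I'$ of size at most $k$, and consider
\[
X(I')=\hocolim_{J,J'}B(N_{J\cup J'}\rtimes H_J)\longrightarrow X'(I')=\hocolim_J B(N_{I'}\rtimes H_J)\longrightarrow BG_{I'}.
\]
For fixed $J$, (H1) identifies the first map with the Borel construction for $H_J$ of the inclusion of $\bigcup_{J'}BN_{J\cup J'}$ into $BN_{I'}$.
This union contains $B_kN_{I'}$.
Hence the inclusion is $(m-1)$-connected, and its relative $\pi_m$ is a quotient of $\pi_m(BN_{I'},B_kN_{I'})$.
By (H4) and Lemma~\ref{lem:hocolim}, the first map is $(m-1)$-connected, with relative $\pi_m$ generated by the image of that group.

The second map is the homotopy pullback of $B_kH_{I'}\subseteq BH_{I'}$ along $BG_{I'}\rightarrow BH_{I'}$.
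It is therefore $(m-1)$-connected, and the splitting identifies its relative $\pi_m$ with $\pi_m(BH_{I'},B_kH_{I'})$.
The splitting maps $\hocolim_{J,J'}BH_J$ into $X(I')$.
So by the exact sequence of the triple, $X(I')\rightarrow BG_{I'}$ is $(m-1)$-connected and its relative $\pi_m$ is generated by the images of the two groups.

Since $\abs I>2k$, the complexes $X(I')$ with $I'\subsetneq I$ cover $X(I)$.
By (H1) and Lemma~\ref{lem:hocolim}, the map $X(I)\rightarrow\partial BG_I$ is $(m-1)$-connected.
Thus $\pi_i(BG_I,X(I))\rightarrow\pi_i(BG_I,\partial BG_I)$ is onto for $i\leq m$.
\end{proof}

\subsection{Baumslag's trick for functors}

Let $\Bbbk$ be $\Z$ or $\F_2$.
The polynomials $f_1=z$ and $f_{i+1}=f_1\cdots f_i+1$ are monic and pairwise comaximal in $\Bbbk[z]$.
We put
\[
R(\Bbbk,r)=\Bbbk[z,f_1^{-1},\dots,f_r^{-1}],\qquad T(r)=\langle f_1,\dots,f_r\rangle\cong\Z^r.
\]
Let $\Phi$ be a functor from $\Bbbk$-modules to groups that commutes with directed colimits.
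Since coordinate projections commute, the groups $\Phi(\Bbbk^J)$ form cubes.
We call $\Phi$ \emph{$(n,k)$-local} if all these cubes are.
For the forgetful functor, the following is the classical trick of~\cite{Bau}; compare also~\cite{Bux,KS}.

\begin{proposition}\label{prop:baumslag}
Suppose that $\Phi$ is $(n,k)$-local, that $r\geq k$, and that $\Phi(\Bbbk^j)$ is of type $F_n$ for all $j\geq0$.
Then $\Phi(M\otimes R(\Bbbk,r))\rtimes T(r)$ is of type $F_n$ for every finitely generated free $\Bbbk$-module $M$.
\end{proposition}
\begin{proof}
Write $R=R(\Bbbk,r)$ and $T=T(r)$.
On $\R^{r+1}$, with basis $e_0,\dots,e_r$, consider the height $h(a)=a_0+\sum_i a_i\deg f_i$.
For $a\in\Z^{r+1}$ let
\[
L(a)=M\otimes\{gf_1^{-a_1}\cdots f_r^{-a_r}\mid g\in\Bbbk[z],\ \deg g\leq h(a)\}.
\]
These free modules increase with $a$, the inclusions split, and their union is $M\otimes R$.
Let $Z$ be the union of the sets $\square\times B\Phi(L(\min\square))$, where $\square$ runs over the closed cubes of the standard cubulation of $\R^{r+1}$.
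The fibres of $Z\rightarrow B\Phi(M\otimes R)$ are constant over open cells, non-empty, and stable under adding non-negative vectors.
Hence they are contractible, and the map is a homotopy equivalence.
Let $f_i$ act on $\R^{r+1}$ as the translation by $(\deg f_i)e_0-e_i$.
Then $T$ acts freely on $Z$, and $Z/T$ is a classifying space of $\Phi(M\otimes R)\rtimes T$.

Let $t=\sum_i\deg f_i$ and let $Z_t$ be the part of $Z$ over the cubes whose top vertex has height at most $t$.
We add the remaining vertices $a$, together with their descending cubes, in the order of increasing height.
Up to homotopy, each step attaches the pair
\begin{equation}\label{eq:link}
\Bigl(B\Phi(L(a)),\ \bigcup_{i=0}^rB\Phi(L(a-e_i))\Bigr).
\end{equation}
As $h(a)>t$, the Chinese remainder theorem shows that $L(a)$ maps onto $\bigoplus_iL(a)/L(a-e_i)$.
So $L(a)$ has a basis $I$ with disjoint subsets $I_0,\dots,I_r$ such that $I\setminus I_i$ spans $L(a-e_i)$.
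A subset of size at most $k$ misses some $I_i$.
Hence~\eqref{eq:link} is $n$-connected, and so is $(Z,Z_t)$.

Over $\{h\leq-1\}$ the space $Z_t$ is the product of this half-space with $B\Phi(0)$.
It therefore deformation retracts equivariantly onto its part over $\{h\geq-1\}$.
Modulo $T$, this part is built from finitely many products of a polytope with some $B\Phi(\Bbbk^j)$.
So up to homotopy $Z_t/T$, and hence $Z/T$, has finite $n$-skeleton.
\end{proof}

\section{Polynomial cubes}\label{sec:poly}

\begin{definition}
An action of an abelian group $E$ on a solvable group $F$ is \emph{admissible} if $H_i(E;H_j(F;\Bbbk))=0$ for every prime field $\Bbbk$ and all $i\geq0$, $j\geq1$ with $i+j\leq n+1$.
\end{definition}

We fix an admissible action.
For a finite set $J$ let $y_i$, $i\in J$, be the coordinates on $\{0,1\}^J$ and let $y_S=\prod_{i\in S}y_i$.
Let $D^d_J$ be the group of maps $\{0,1\}^J\rightarrow E$ of the form $\sum_{\abs S\leq d}y_Se_S$ with $e_S\in E$.
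The coefficients $e_S$ are unique.
With the pointwise action we form
\[
G^d_J=\Map(\{0,1\}^J,F)\rtimes D^d_J.
\]
For $J\subseteq I$ we identify $G^d_J$ with the group of functions in $G^d_I$ that only depend on the variables in $J$.
This gives a cube of groups.
The \emph{based} subgroups of $G^d_J$ and $D^d_J$ consist of the functions that are trivial at $0$.

\begin{lemma}\label{lem:homology}
Let $d\geq n+1$.
Then $D^d_J\rightarrow G^d_J$ induces an isomorphism on $H_j(-;\Bbbk)$ for $j\leq n+1$ and all prime fields $\Bbbk$, and the same holds for the based subgroups.
In particular, $H_j(BG^d_J,BD^d_J;\Z)=0$ for $j\leq n$.
\end{lemma}
\begin{proof}
Let $1\leq j\leq n+1$.
By the K\"unneth formula, the $j$th homology of the normal subgroup is a direct sum of $D^d_J$-modules $N=\bigotimes_{u\in Z}H_{j_u}(F;\Bbbk)$ with $Z\subseteq\{0,1\}^J$, $j_u\geq1$ and $\sum j_u=j$.
In the based case $0\notin Z$.
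Fix $u\in Z$.
Some product $g$ of at most $n+1$ factors $y_i$ or $1-y_i$ equals $1$ at $u$ and vanishes on $Z\setminus\{u\}$, and in the based case also at $0$.
The subgroup $gE\cong E$ acts only on the tensor factor at $u$.
So $H_i(gE;N)=0$ for $i\leq n+1-j$.
By the Hochschild--Serre spectral sequence the same holds for $D^d_J$, respectively its based subgroup, in place of $gE$.
The spectral sequence of the split extension now gives the first claim.
By universal coefficients, the relative integral homology in degrees at most $n$ is both torsion and torsion-free.
\end{proof}

\begin{theorem}\label{thm:cube}
There is a number $k$, depending only on $n$, such that the cubes $(G^{2n}_J)_J$ are $(n,k)$-local for every admissible action.
\end{theorem}
\begin{proof}
We show by induction on $m\in\{1,\dots,n\}$ that for $d\geq n+m$ the cubes $(G^d_J)$ are $(m,k)$-local for some $k=k(m,d)$.

Let $m=1$.
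Lemma~\ref{lem:homology} for $J=\emptyset$ shows that $F/[F,E]$ is perfect.
As $F$ is solvable, $F=[F,E]$.
For $Z\subseteq\{0,1\}^J$ let $F_Z$ be the group of $F$-valued functions that are constant on $Z$ and trivial elsewhere.
For $g\in\{y_i,1-y_i\}$ we have $[F_Z,gE]=F_{Z\cap\{g=1\}}$.
Thus $G^d_J$ is generated by $D^d_J$ and the constant functions, and we can take $k(1,d)=d$.

Let $m\geq2$ and let $k$ be the maximum of $k(m-1,d-1)$, $k(m-1,d)$ and $md$.
We show that $(BG^d_I,\partial BG^d_I)$ is $m$-connected if $I=I'\sqcup\{i\}$ and $\abs{I'}>2k$.
For $J\subseteq I'$ we have $G^d_{J\cup\{i\}}=N_J\rtimes G^d_J$, where $N_J\cong G^{d-1}_J$ consists of the functions that are trivial on $\{y_i=0\}$.
We apply Lemma~\ref{lem:semidirect} to this cube over $I'$, whose boundary is $Z=\bigcup_{J\subsetneq I'}BG^d_{J\cup\{i\}}$.
The complex $\partial BG^d_I$ arises from $Z$ by attaching the $(m-1)$-connected pair $(BG^d_{I'},\partial BG^d_{I'})$.
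It follows that $(BG^d_I,\partial BG^d_I)$ is $(m-1)$-connected.
Since $BG^d_{I'}\subseteq\partial BG^d_I$, it also follows that $M=\pi_m(BG^d_I,\partial BG^d_I)$ is generated by the image of $\pi_m(BN_{I'},B_kN_{I'})$ alone.

Put $X=BG^{d-1}_{I'}$, $A=B_kG^{d-1}_{I'}$ and $M'=\pi_m(X,A)$.
Let
\[
\mu\colon G^{d-1}_{I'}\times G^{d-1}_{I'}\rightarrow G^d_I
\]
send $(g_0,g_1)$ to the function that equals $g_0$ on $\{y_i=0\}$ and $g_1$ on $\{y_i=1\}$.
As $\abs{I'}>2k$, it maps $A\times A$ into $\partial BG^d_I$.
So it induces a homomorphism $\mu_*\colon M'\times M'\rightarrow M$ that is equivariant for $\pi_1(A)\times\pi_1(A)$.
We have seen that $\mu_*(1\times M')$ generates $M$.
The diagonal of $X\times X$ is mapped into $BG^d_{I'}$, and hence $\mu_*(1,\xi)=\mu_*(\xi^{-1},1)$.
For $\gamma\in\pi_1(A)$ this gives
\[
\mu_*(1,\gamma\xi)=(1,\gamma)\cdot\mu_*(\xi^{-1},1)=\mu_*(\xi^{-1},1)=\mu_*(1,\xi).
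\]
By the relative Hurewicz theorem~\cite[Theorem 4.37]{Hat}, the map $\mu_*(1,-)$ factors through $H_m(X,A;\Z)$.

By Lemma~\ref{lem:homology} and (H1), the pairs $(X,BD^{d-1}_{I'})$ and $(A,B_kD^{d-1}_{I'})$ have no integral homology in degrees at most $m$.
By Lemma~\ref{lem:easy}(2) the same is true of $(BD^{d-1}_{I'},B_kD^{d-1}_{I'})$.
Therefore $H_m(X,A;\Z)=0$, and $M$ is trivial.
\end{proof}

From now on $d=2n$, and $k$ is as in Theorem~\ref{thm:cube}.

\section{A solvable group that contains an extension of itself}\label{sec:base}

In this section $r=\max(k,2n^2)$, $R=R(\F_2,r)$ and $T=T(r)$.
Consider an admissible action of a finite elementary abelian $2$-group $E$ on $F$.
For an $\F_2$-vector space $W$ with profinite dual $W^*$, let $\cK_F(W)$ be the group of locally constant maps $W^*\rightarrow F\rtimes E$ that are trivial at $0$ and whose $E$-component is a polynomial function of degree at most $d$.
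The functor $\cK_F$ commutes with directed colimits, and $G^d_J=\cK_F(\F_2^J)\rtimes(F\rtimes E)$.
By Theorem~\ref{thm:cube} and Lemma~\ref{lem:easy}(1), it is $(n,k)$-local.

\begin{lemma}\label{lem:functions}
Let $\Lambda$ act on a group $N$, and on $F$ by automorphisms that commute with $E$.
Suppose that $(F^j\times N)\rtimes\Lambda$ is of type $F_n$ for all $j\geq0$.
Then so is $\bigl((\cK_F(\F_q\otimes R)\rtimes T)\times N\bigr)\rtimes\Lambda$ for every power $q$ of $2$.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{prop:baumslag} to $\Phi(W)=\cK_F(W)\rtimes(N\rtimes\Lambda)$.
The group $\Phi(\F_2^j)$ contains $(F^{2^j-1}\times N)\rtimes\Lambda$ with finite index.
\end{proof}

We apply this lemma twice.
The first application produces an admissible group that contains $\Z\wr\Z^r$, and that group is the input for the second.

\subsection{The first step}

The action of $\{\pm1\}$ on $A=\Z[1/2]$ is admissible.
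Fix $q=2^\lambda$ with $\lambda>(n+1)d$, and put $W=\F_q\otimes R$ and $K=\cK_A(W)$.
This group is metabelian.
Let $\delta$ act on $A$, and hence on $K$, by doubling.
The groups $A^i\rtimes\langle\delta\rangle$ are ascending HNN extensions of $\Z^i$.
By Lemma~\ref{lem:functions} and induction on $j$,
\begin{equation}\label{eq:step1}
(A^i\times(K\rtimes T)^j)\rtimes\langle\delta\rangle\ \text{ is of type $F_n$ for all } i,j\geq0.
\end{equation}
Let $\Theta=\langle\theta_0\rangle\times T\cong\Z^{r+1}$, with basis $\theta_0$ and $\theta_i=f_i$.
We let $\theta_0$ act on $W$, and hence on $K$, as a generator $\zeta$ of $\F_q^\times$.

\begin{lemma}\label{lem:scalars}
For $1\leq j\leq n+1$ and every prime field $\Bbbk$, no generator of $\F_q^\times$ has the eigenvalue $1$ on $H_j(K;\Bbbk)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:homology} we can replace $K$ by the group $D$ of polynomial functions $W^*\rightarrow\F_2$ of degree at most $d$ that vanish at $0$.
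So only $\Bbbk=\F_2$ matters.
The divided power $H_j(D;\F_2)\subseteq D^{\otimes j}$ is a subquotient of a sum of modules $W^{\otimes i}$ with $1\leq i\leq jd<\lambda$.
Hence the eigenvalues of $\zeta$ have the form $\zeta^a$, where $a$ is a non-empty sum of fewer than $\lambda$ powers of $2$.
Reducing exponents modulo $\lambda$ and merging equal terms shows that $2^\lambda-1$ does not divide $a$.
The same argument applies to any other generator.
\end{proof}

\subsection{The second step}

\begin{lemma}\label{lem:characters}
There are a finite elementary abelian $2$-group $E$ and disjoint sets $\Psi_0,\dots,\Psi_r$ of characters $E\rightarrow\{\pm1\}$ with the following properties.
\begin{enumerate}
\item No non-empty product of at most $n+1$ distinct members of $\bigcup_i\Psi_i$ is trivial.
\item For each $i$, every character of a subgroup $E'\leq E$ of rank at most $n+1$ extends to a member of $\Psi_i$.
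\end{enumerate}
\end{lemma}
\begin{proof}
Let $E=\F_2^s$ and draw $s^2$ characters for each $i$, uniformly and independently.
The probability that some product of between $1$ and $n+1$ of the draws is trivial is at most $((r+1)s^2+1)^{n+1}2^{-s}$.
The probability that (2) fails is at most $(r+1)2^{(s+1)(n+1)}(1-2^{-n-1})^{s^2}$.
Both tend to $0$ as $s\rightarrow\infty$.
\end{proof}

The group $E$ acts on $\Map(E,K\rtimes\Theta)$ by translation.
Let $V\leq\Map(E,\Theta)$ be the lattice whose basis consists of the functions $\theta_i^{\psi}$ with $\psi\in\Psi_i$.
Then $E$ acts on the span of $\theta_i^\psi$ through $\psi$.
Property (2) and Fourier inversion on $E'=\langle Z\rangle$ give the following.
\begin{enumerate}
\item[$(\ast)$] Let $Z\subseteq E$ have at most $n+1$ elements, let $e\in Z$ and let $0\leq i\leq r$. Then some $v\in V$ is trivial on $Z\setminus\{e\}$ and satisfies $v(e)=\theta_i^{\abs{E'}}$.
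\end{enumerate}
Put $F_1=K^E\rtimes V$.
The Frobenius map of the ring $W$ and the squaring map of $\Theta$ define an injective endomorphism $\varphi$ of $F_1$ that commutes with $\delta$ and $E$.
Let $F$ be the direct limit of $F_1$ along $\varphi$.
It has derived length at most $3$ and carries commuting actions of $E$ and of $\Lambda=\langle\varphi\rangle\times\langle\delta\rangle\cong\Z^2$.

\begin{lemma}\label{lem:fibre}
The action of $E$ on $F$ is admissible, $F^j\rtimes\Lambda$ is of type $F_n$ for all $j\geq0$, and $F$ contains $\Z\wr\Z^r$.
\end{lemma}
\begin{proof}
Let $1\leq j\leq n+1$.
Each K\"unneth summand of $H_j(K^E;\Bbbk)$ involves between $1$ and $n+1$ factors.
Since $\zeta^{\abs{E'}}$ generates $\F_q^\times$, Lemma~\ref{lem:scalars} and $(\ast)$ provide a $v\in V$ that acts on the summand with finite order and without the eigenvalue $1$.
Then $v-1$ is bijective on it, so $V$ has no homology with these coefficients.
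It follows that $H_j(F_1;\Bbbk)=\bigwedge^j(V\otimes\Bbbk)$, and therefore
\[
H_j(F;\Bbbk)=\textstyle\bigwedge^j(V\otimes\Z[1/2]\otimes\Bbbk).
\]
This vanishes for $\Bbbk=\F_2$.
Otherwise it is a sum of non-trivial characters of $E$ by Lemma~\ref{lem:characters}(1).
Thus the action is admissible.

The group $F^j\rtimes\Lambda$ is an ascending HNN extension of $K^\Omega\rtimes(V^j\times\langle\delta\rangle)$, where $\Omega=E\times\{1,\dots,j\}$.
By Lemma~\ref{lem:easy}, the groups $K^{Z}\rtimes(V^j\times\langle\delta\rangle)$ with $Z\subseteq\Omega$ form an $(n,n)$-local cube.
By (H1) and (H5) it is enough to show that they are of type $F_n$ for $\abs Z\leq n$.
In this case $V^j\rightarrow\Theta^Z$ has finite cokernel by $(\ast)$, and its kernel splits off as a direct factor.
Since $\theta_0$ acts with finite order, the group is commensurable with the product of $(K\rtimes T)^Z\rtimes\langle\delta\rangle$ and a finitely generated free abelian group.
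Now~\eqref{eq:step1} applies.

Finally, let $a\in K$ be the $A$-valued indicator function of $\{x\in W^*\mid x(1)=1\}$.
Its $T$-translates $x\mapsto(1-(-1)^{x(t)})/2$ are linearly independent.
Place $a$ in the coordinate $0\in E$ and choose $\psi_i\in\Psi_i$.
Then $a,\theta_1^{\psi_1},\dots,\theta_r^{\psi_r}$ generate $\Z\wr\Z^r$.
\end{proof}

\begin{theorem}\label{thm:base}
There is a solvable group $P_*$ of type $F_n$ and of derived length at most $5$ that has a subgroup isomorphic to a semidirect product $L\rtimes P_*$, where $L$ contains all finite direct powers of $\Z\wr\Z^{2n^2}$.
\end{theorem}
\begin{proof}
Let $P_*=\cK_F(R)\rtimes(T\times\Lambda)$.
Its derived length is at most $5$, and it is of type $F_n$ by Lemmas~\ref{lem:functions} and~\ref{lem:fibre}.
Let $R_0\subseteq R$ and $T_0\leq T$ be the sets of squares.
The Frobenius map identifies $P_*$ with $\cK_F(R_0)\rtimes(T_0\times\Lambda)$.
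We have a $T_0$-invariant decomposition $R=R_0\oplus zR_0$.
The projection to $R_0$ induces a retraction of the subgroup $\cK_F(R)\rtimes(T_0\times\Lambda)$ onto this copy of $P_*$.
Its kernel $L$ contains all locally constant $F$-valued functions supported in the Cantor set $\{x\in R^*\mid x(z)=1\}$.
Hence $L$ contains all finite direct powers of $F$.
\end{proof}

\section{Compressing abelian groups of infinite rank}\label{sec:approx}

We now turn to Theorem~\ref{thm:C} and drop the notation of Section~\ref{sec:base}.
Let $R=R(\Z,n)$, $T=T(n)$ and $E=\Z^{n+1}$.
Let $N=k+1$ and $[N]=\{1,\dots,N\}$.
Let $V_s$ be the group of integer-valued polynomials of degree at most $s$ on $E$, and let $V=\bigcup_sV_s$.
The group $E$ acts on $V$ by translation.

\begin{lemma}\label{lem:polynomials}
The action of $E$ on $V^l$ is admissible for every $l\geq0$.
\end{lemma}
\begin{proof}
Let $\Bbbk$ be a prime field and $V_\Bbbk=V\otimes\Bbbk$.
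On integer-valued polynomials in one variable, the difference operator is onto with kernel $\Z$.
By the K\"unneth formula, $H_i(E;V_\Bbbk)=0$ for $i\leq n$.
Each $V_\Bbbk^{\otimes(j-1)}$ has an exhaustive ascending filtration whose quotients are trivial modules.
Hence $H_i(E;V_\Bbbk^{\otimes j})=0$ for $i\leq n$ and $j\geq1$.

We claim that $H_i(E;\Psi(V_\Bbbk))=0$ for $i\leq n$ and every polynomial endofunctor $\Psi$ of $\Bbbk$-vector spaces, in the sense of Eilenberg and Mac Lane, that vanishes at $0$ and commutes with directed colimits.
We use induction on $i$, and for fixed $i$ on the degree $j$ of $\Psi$.
The $j$th cross effect is additive in each variable, so it has the form $W_1\otimes\dots\otimes W_j\otimes C$.
Summation $W^j\rightarrow W$ gives a natural map $W^{\otimes j}\otimes C\rightarrow\Psi(W)$ that is onto on $j$th cross effects.
Its cokernel has smaller degree and thus has vanishing $H_i$.
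Its image has vanishing $H_i$ because the source does and the kernel has vanishing $H_{i-1}$.
This proves the claim.
Now apply it to $H_j(V^l;\Bbbk)=\bigwedge^j(V_\Bbbk^l)$.
\end{proof}

For $J\subseteq[N]$ put $D_J=D^d_J$ and $V_{s,J}=\Map(\{0,1\}^J,V_s)$.
Both groups are free abelian of finite rank, and $D_J$ acts on $V_{s,J}$.

In this section we use the model $(\R\otimes\Lambda)\times_\Lambda\lVert M\rVert$ for $B(M\rtimes\Lambda)$ when $\Lambda$ is free abelian with a given finite basis.
Here $\R\otimes\Lambda$ carries its standard cubulation, and $\lVert M\rVert$ is the bar construction with one $i$-cell for each element of $M^i$, degenerate or not.
This model is naturally equivalent to the nerve.
For an abelian group $F$ let
\[
\mathcal Y_s(F)=\hocolim_{J\subseteq[N]}B((F\otimes V_{s,J})\rtimes D_J),
\]
and let $\mathcal X_s(F)\subseteq\mathcal Y_s(F)$ be the homotopy colimit over the proper subsets.

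\begin{lemma}\label{lem:natural}
For every $s$ there are an $s'$ and a homotopy in $\mathcal Y_{s'}(F)$, natural in $F$ and stationary on $\mathcal X_s(F)$, that moves $\mathcal X_s(F)\cup\mathcal Y_s(F)^{(n)}$ into $\mathcal X_{s'}(F)$.
\end{lemma}
\begin{proof}
Let $\mathcal X_\infty\subseteq\mathcal Y_\infty$ denote the unions over all $s$.
By Lemma~\ref{lem:polynomials}, Theorem~\ref{thm:cube} and (H1), the pair $(\mathcal Y_\infty(\Z^l),\mathcal X_\infty(\Z^l))$ is $n$-connected for every $l$.
A cell of $\mathcal Y_s(F)$ is given by a chain of subsets with least member $J$, a cell of the torus $BD_J$, and an element of some $(F\otimes V_{s,J})^i$.
So the cells of dimension at most $n$ fall into finitely many families, each naturally parametrized by $\operatorname{Hom}(\Z^l,F)$ for some $l$.

We construct the homotopy in $\mathcal Y_\infty(F)$ one family at a time, in the order of increasing dimension.
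By $n$-connectedness it extends over the cell of $\mathcal Y_s(\Z^l)$ that corresponds to the identity of $\Z^l$.
Naturality then defines it on the whole family, for all $F$.
Only finitely many compact homotopies are chosen, so one $s'$ is enough.
\end{proof}

Let $\cJ$ be the poset of pairs $(J,J')$ of disjoint subsets of $[N]$, ordered by inclusion in both entries.
We write $\top=([N],\emptyset)$.
Let $A$ be a finite set and let $F$ be a $T^A$-module.
For $\bj=(J_\beta,J'_\beta)_{\beta\in A}\in\cJ^A$ put
\[
G_s(F,\bj)=\Bigl(F\otimes\bigotimes_{\beta\in A}V_{s,J_\beta}\Bigr)\rtimes\prod_{\beta\in A}\bigl(D_{J_\beta}\times T^{J'_\beta}\bigr).
\]
Here $D_{J_\beta}$ acts on $V_{s,J_\beta}$, and $T^{J'_\beta}$ acts on $F$ through its multiplication map to the $\beta$th factor of $T^A$.
Let $\cW_s(A,F)$ be the Grothendieck construction of this diagram over $\cJ^A$.

\begin{proposition}\label{prop:finite}
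Let $F=M\otimes R^{\otimes I}$, where $M$ is free abelian of finite rank.
Suppose that $T^A$ acts through the map $T^A\rightarrow T^I$ that multiplies along the fibres of a surjection $A\rightarrow I$.
Then $(\abs{\cW_s(A,F)})_s$ is essentially $n$-finite.
\end{proposition}
\begin{proof}
By (H3) we may work with iterated homotopy colimits.
Let $\cJ_-=\cJ\setminus\{\top\}$, and for $A'\subseteq A$ let $Z_s(A')$ be the homotopy colimit over $\cJ_-^{A'}\times\cJ^{A\setminus A'}$.
Fix $\beta\notin A'$.
A chain in $\cJ$ that contains $\top$ consists of pairs $(J,\emptyset)$.
Hence $Z_s(A')$ arises from $Z_s(A'\cup\{\beta\})$ by attaching the homotopy colimit, over the coordinates $\beta'\neq\beta$, of the pairs
\[
(\R\otimes\Lambda')\times_{\Lambda'}(\mathcal Y_s(F'),\mathcal X_s(F')),
\]
where $F'=F\otimes\bigotimes_{\beta'\neq\beta}V_{s,J_{\beta'}}$ and $\Lambda'=\prod_{\beta'\neq\beta}(D_{J_{\beta'}}\times T^{J'_{\beta'}})$.
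By naturality, the homotopies of Lemma~\ref{lem:natural} are $\Lambda'$-equivariant and compatible with each other.
They move $Z_s(A')^{(n)}$ into $Z_{s'}(A'\cup\{\beta\})$.
Repeating this for all $\beta$, we move $Z_s(\emptyset)^{(n)}$ into some $Z_{s''}(A)$.

It remains to see that each $Z_s(A)$ has finite $n$-skeleton up to homotopy.
Let $\cJ_+$ be the set of pairs with $J'\neq\emptyset$.
For $J\neq[N]$, the part of $\cJ_+$ above $(J,\emptyset)$ deformation retracts onto the contractible poset of non-empty subsets of $[N]\setminus J$.
By (H2) we may therefore compute $Z_s(A)$ over $\cJ_+^A$.
For $\bj\in\cJ_+^A$ the map $\prod_\beta T^{J'_\beta}\rightarrow T^I$ is onto.
So $G_s(F,\bj)$ has the form $(M'\otimes R^{\otimes I})\rtimes(\Lambda\times T^I)$, where $M'$ and $\Lambda$ are free abelian of finite rank and $\Lambda$ acts on $M'$.

Such groups are of type $F_n$ by induction on $\abs I$.
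For $I=\emptyset$ they are polycyclic.
For $I=I'\sqcup\{i\}$ we apply Proposition~\ref{prop:baumslag} to
\[
\Phi(W)=(W\otimes M'\otimes R^{\otimes I'})\rtimes(\Lambda\times T^{I'}),
\]
which is $(n,n)$-local by Lemma~\ref{lem:easy}.
Now (H5) completes the proof.
\end{proof}

\section{Counter machines}\label{sec:machines}

Let $P$ and $U$ be as in Theorem~\ref{thm:C}.
Put $\Gamma=U\rtimes P$ and let $Y$ be the $n$-skeleton of a simplicial classifying space of $\Gamma$.
We factor the canonical map $Y\rightarrow B\Gamma$ through a complex whose cells come in finitely many families, each parametrized by an orthant.

\subsection{Counter diagrams}

We call $0,\dots,n$ \emph{colours}.
For a non-empty set $B$ of colours let $M(B)\leq\Z^B$ be the group of vectors with coordinate sum $0$.

\begin{definition}\label{def:diagram}
A \emph{counter diagram} consists of a category $\cC$ with finite nerve, a number $c$, and the following data.
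\begin{enumerate}
\item For each object $\sigma$, a set $I_\sigma\subseteq\{1,\dots,c\}$ and a non-empty set $B_\sigma$ of colours. Both increase along morphisms.
\item For each morphism $\alpha\colon\sigma\rightarrow\tau$, elements $w_\alpha\in\N_0^{I_\tau}$ and $p_\alpha\in P$ with $w_{\alpha'\alpha}=w_{\alpha'}+w_\alpha$ and $p_{\alpha'\alpha}=p_{\alpha'}p_\alpha$. The $P_b$-component of $p_\alpha$ is trivial for all $b\in B_\sigma$.
\item For each $w\in\N_0^{I_\sigma}$, a homomorphism $\phi_{\sigma,w}\colon M(B_\sigma)\rightarrow U$, such that $\phi_{\tau,w+w_\alpha}$ restricts to $p_\alpha\phi_{\sigma,w}$ for every $\alpha\colon\sigma\rightarrow\tau$.
\end{enumerate}
Its \emph{unfolding} $\widehat\cC$ has the objects $(\sigma,w)$ with $w\in\N_0^{I_\sigma}$, and a morphism $(\sigma,w)\rightarrow(\tau,w+w_\alpha)$ for each $\alpha\colon\sigma\rightarrow\tau$.
\end{definition}

Put $m_\alpha=e_{\min B_\sigma}-e_{\min B_\tau}\in M(B_\tau)$, where the $e_b$ are the standard basis vectors.
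By (3), sending the above morphism to $\phi_{\tau,w+w_\alpha}(m_\alpha)\cdot p_\alpha$ defines a functor $\gamma\colon\widehat\cC\rightarrow\Gamma$.

\begin{proposition}\label{prop:machine}
There are a counter diagram and a map $Y\rightarrow\abs{\widehat\cC}$ whose composition with $\abs\gamma$ is homotopic to the canonical map $Y\rightarrow B\Gamma$.
\end{proposition}

\subsection{Reversible machines}

For $v\in\N_0^c$ let $v\wedge K$ be the vector with entries $\min(v_a,K)$.
A partial map $\nu$ from $\N_0^c$ to itself is a \emph{counter map} if, for some $K$, both whether $\nu(v)$ is defined and the difference $\nu(v)-v$ depend only on $v\wedge K$.
We call the last coordinate of $v$ its \emph{state}.
The following is essentially due to Minsky~\cite{Min} and Morita~\cite{Mor}.

\begin{lemma}\label{lem:reversible}
For every recursively enumerable $\mathcal R\subseteq\N_0^2$ there is an injective counter map $\nu$ with the following properties.
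No value of $\nu$ has state $0$, and $\nu$ is undefined in state $1$.
The orbit of $(i,i',0,\dots,0)$ reaches state $1$ if and only if $(i,i')\in\mathcal R$.
\end{lemma}
\begin{proof}
Every recursively enumerable set is the halting set of a deterministic counter machine~\cite{Min}.
This gives a counter map $\nu_0$ that uses finitely many states and has all the required properties except injectivity.
Its domain is a disjoint union of sets $O_0,\dots,O_{m-1}$, each defined by a value of $v\wedge K$.
We add two counters $h,h'$ and a phase in $\{*,\dagger,0,\dots,m-1\}$, and use the rules
\begin{gather*}
(v,h,0,*)\mapsto(\nu_0(v),h,0,j)\quad\text{for } v\in O_j,\\
(v,h+1,h',j)\mapsto(v,h,h'+1,j),\qquad (v,0,h',j)\mapsto(v,j,h',\dagger),\\
(v,h,h'+1,\dagger)\mapsto(v,h+m,h',\dagger),\qquad (v,h,0,\dagger)\mapsto(v,h,0,*).
\end{gather*}
The last four apply only if the state of $v$ is not $0$.
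Each rule is injective and their images are disjoint.
Together they carry out a step of $\nu_0$ and replace $h$ by $mh+j$.
The new states are the pairs of an old state and a phase, numbered so that $(0,*)$ is $0$ and $(1,*)$ is $1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:machine}}

\emph{Step 1: an enumerable poset.}
Since $P$ is of type $F_n$, the projection $\Gamma\rightarrow P$ is induced by a map from $Y$ to a finite simplicial complex $C_0$ with fundamental group $P$.
After subdividing $Y$ we may assume that this map is simplicial.
We subdivide both sides barycentrically and colour the vertices of $Y$ by dimension.
Let $C$ be the finite complex whose simplices are the sets of pairs (vertex of $C_0$, colour) that have distinct colours and lie over a simplex of $C_0$.
Let $\widetilde C\rightarrow C$ be the pullback of the universal cover of $C_0$.
We obtain a colour-preserving simplicial map $Y\rightarrow C$ with an equivariant lift $\widetilde Y\rightarrow\widetilde C$.

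Let $\cD$ be the poset of simplices of $C$, and let $B_\delta$ be the set of colours of $\delta\in\cD$.
The cover $\widetilde C$ is the fibre product of a $P'$-cover and one $P_b$-cover for each colour $b$.
Choose a lift of each vertex of colour $b$ to the $P_b$-cover.
Then choose a lift $\widetilde\delta$ of each simplex that agrees with these choices at its vertices.
For $\delta\leq\delta'$ define $p(\delta,\delta')\in P$ by $p(\delta,\delta')\widetilde\delta\subseteq\widetilde{\delta'}$.
This is a functor, and its $P_b$-component is trivial for $b\in B_\delta$.

Using expressions in the generators of $U$, we list all homomorphisms $M(B_\delta)\rightarrow U$, with repetitions, as $\phi_{\delta,i}$, $i\in\N_0$.
Let $\mathcal E$ be the set of pairs $e=(\delta<\delta')$.
Since equality in $U$ is recursively enumerable, so are the sets
\[
\mathcal R_e=\{(i,i')\mid\phi_{\delta',i'}\text{ restricts to }p(\delta,\delta')\phi_{\delta,i}\}.
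\]
We order $\mathcal V=\cD\times\N_0$ by declaring $(\delta,i)<(\delta',i')$ if $e=(\delta<\delta')\in\mathcal E$ and $(i,i')\in\mathcal R_e$.
Sending this relation to
\begin{equation}\label{eq:cocycle}
\phi_{\delta',i'}(e_{\min B_\delta}-e_{\min B_{\delta'}})\cdot p(\delta,\delta')
\end{equation}
defines a functor $\gamma_0\colon\mathcal V\rightarrow\Gamma$.

Choose a $\Gamma$-equivariant map $u$ from the vertices of $\widetilde Y$ to $U=\Gamma/P$.
A simplex $y$ of $Y$ over $\delta=\delta(y)$ has a unique lift $\widetilde y$ over $\widetilde\delta$ such that $u$ vanishes at its vertex of least colour.
Choose $i(y)$ such that $\phi_{\delta,i(y)}$ is the map $(a_b)\mapsto\sum_ba_bu(\widetilde y_b)$, where $\widetilde y_b$ is the vertex of colour $b$.
Then $y\mapsto(\delta(y),i(y))$ is order-preserving.
For $y<y'$, the element~\eqref{eq:cocycle} is the deck transformation that moves $\widetilde y$ into $\widetilde{y'}$.
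So we get a map $\iota\colon Y\rightarrow\abs{\mathcal V}$ such that $\abs{\gamma_0}\circ\iota$ is homotopic to the canonical map.

\medskip
\emph{Step 2: a system of machines.}
The construction is modelled on the state complexes of Abrams and Ghrist~\cite{AG}.
For $e\in\mathcal E$ let $\nu_e$ be the counter map on $\N_0^{c_e}$ that Lemma~\ref{lem:reversible} provides for $\mathcal R_e$.
We let it act on its own factor of
\[
\N_0^c=\N_0^{\cD}\times\prod_{e\in\mathcal E}\N_0^{c_e}.
\]
For $\delta\in\cD$ we define a further counter map $\nu_\delta$.
It is defined when all machines $e$ that involve $\delta$ are in state $0$.
It adds $1$ to the coordinate $\delta$ and to the corresponding input coordinate of each of these machines.
Two distinct elements of $\cD\sqcup\mathcal E$ are \emph{independent} unless one of them is a pair that involves the other.
If $g$ and $g'$ are independent, then $\nu_g$ changes neither the applicability nor the effect of $\nu_{g'}$.

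A \emph{cell} is a triple $\omega=(v,\Theta,\kappa)$ with the following properties:
\begin{itemize}
\item $v\in\N_0^c$, and $\Theta$ is a set of pairwise independent $g$ for which $\nu_g(v)$ is defined;
\item $\kappa$ is a non-empty chain in $\cD$ that is disjoint from $\Theta$;
\item for all $\delta<\delta'$ in $\kappa$, the machine $(\delta<\delta')$ is in state $1$ at $v$.
\end{itemize}
Its dimension is $\abs\Theta+\abs\kappa-1$.
Its \emph{faces} are the cells $(\nu_{\Theta''}(v),\Theta',\kappa')$, where $\Theta'$ and $\Theta''$ are disjoint subsets of $\Theta$, $\nu_{\Theta''}=\prod_{g\in\Theta''}\nu_g$, and $\emptyset\neq\kappa'\subseteq\kappa$.

For $\mathbf i\in\N_0^{\cD}$ and $\mathbf t\in\N_0^{\mathcal E}$ put
\[
v(\mathbf i,\mathbf t)=\bigl(\mathbf i,\ (\nu_e^{t_e}(i_\delta,i_{\delta'},0,\dots,0))_{e=(\delta<\delta')}\bigr)
\]
whenever this is defined, and call these vectors \emph{reachable}.
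In such a vector, the machine $e$ is in state $0$ exactly if $t_e=0$.
Together with the injectivity of the $\nu_e$, this shows that the set of reachable vectors is closed under all $\nu_g$ and $\nu_g^{-1}$.
Hence the vector of a face is reachable if and only if the vector of the cell is.

Put $\delta(\omega)=\min\kappa$.
Let $\phi_\omega\colon M(B_{\delta(\omega)})\rightarrow U$ be $\phi_{\delta(\omega),v_{\delta(\omega)}}$ if $v$ is reachable, and $0$ otherwise.
If $v$ is reachable, then $\{(\delta,v_\delta)\mid\delta\in\kappa\}$ is a chain in $\mathcal V$, and every face of $\omega$ gives a subchain.
So in both cases $\phi_{\omega'}$ restricts to $p(\delta(\omega),\delta(\omega'))\phi_\omega$ for every face $\omega'$ of $\omega$.

\medskip
\emph{Step 3: the counter diagram.}
Choose $K\geq2$ that works for all counter maps $\nu_g$ and bounds the entries of all differences $\nu_{\Theta''}(v)-v$ in absolute value.
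A $j$-dimensional cell $\sigma=(v,\Theta,\kappa)$ is a \emph{model} if all entries of $v$ are at most $(j+1)K$.
In this case we put $I_\sigma=\{a\mid v_a=(j+1)K\}$.
There are finitely many models, and each cell is uniquely of the form $\sigma+w=(v+w,\Theta,\kappa)$ with $\sigma$ a model and $w\in\N_0^{I_\sigma}$.

The objects of $\cC$ are the models.
A morphism $\alpha\colon\sigma\rightarrow\tau$ is a vector $w_\alpha\in\N_0^{I_\tau}$ such that $\tau+w_\alpha$ is a face of $\sigma$.
Passing to a proper face lowers the dimension and changes each entry by at most $K$.
So $I_\sigma\subseteq I_\tau$, and the faces of $\sigma+w$ are exactly the cells $\tau+w+w_\alpha$.
Morphisms therefore compose by addition, the nerve of $\cC$ is finite, and $\widehat\cC$ is the poset of all cells, with arrows pointing to faces.
The data $B_\sigma=B_{\delta(\sigma)}$, $p_\alpha=p(\delta(\sigma),\delta(\tau))$ and $\phi_{\sigma,w}=\phi_{\sigma+w}$ form a counter diagram.
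On reachable cells, $\gamma$ is the composition of $\gamma_0$ with the order-preserving map $\pi\colon\omega\mapsto(\delta(\omega),v_{\delta(\omega)})$.

\medskip
\emph{Step 4: the map.}
Let $Z\subseteq\R^{\cD\sqcup\mathcal E}\times\abs{\cD}$ be the union of those polytopes $((\mathbf i,\mathbf t)+[0,1]^\Theta)\times\abs\kappa$ for which $(v(\mathbf i,\mathbf t),\Theta,\kappa)$ is a cell.
Faces of polytopes correspond to faces of cells.
So barycentric subdivision gives a map $Z\rightarrow\abs{\widehat\cC}$.

For $y<y'$ in $Y$ let $t(y,y')$ be the number of steps after which the machine $(\delta(y)<\delta(y'))$ reaches state $1$ on the input $(i(y),i(y'))$.
For $j=0,1,2$ put
\[
\rho_j(\lambda)=\min(1,\max(0,3(n+1)\lambda-j)).
\]
A point in the barycentric subdivision of $Y$ is a convex combination $\sum_y\lambda_yy$ over a chain of at most $n+1$ simplices.
We send it to the point with the coordinates
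\[
i_{\delta(y)}=\rho_0(\lambda_y)\,i(y),\qquad t_{(\delta(y)<\delta(y'))}=\rho_1(\lambda_y)\rho_1(\lambda_{y'})\,t(y,y'),
\]
all others being $0$, and with $\abs{\cD}$-component proportional to $\sum_y\rho_2(\lambda_y)\delta(y)$.
This sum is not zero, because some $\lambda_y$ is at least $1/(n+1)$.

Note that $\rho_{j+1}(\lambda)>0$ implies $\rho_j(\lambda)=1$.
So a machine only runs once both of its inputs have their final values.
Moreover, a simplex $\delta(y)$ only enters the $\abs{\cD}$-component once $i_{\delta(y)}=i(y)$, and two simplices only do so together once their machine is in state $1$.
Hence we have defined a continuous map $Y\rightarrow Z$.
Its composition with $Z\rightarrow\abs{\widehat\cC}$ and $\abs\pi$ sends each simplex $\Delta$ of the barycentric subdivision into the simplex $\iota(\Delta)$.
It is therefore homotopic to $\iota$, which proves the proposition.\qed

\section{The geometric main result}\label{sec:geom}

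In this section we prove Theorem~\ref{thm:C}.
We keep the notation of Section~\ref{sec:approx} and fix a counter diagram as in Proposition~\ref{prop:machine}.

\subsection{From counters to rings}

Write $z_0,\dots,z_c$ for the variables of $R^{\otimes(c+1)}$ and put $x_a=z_a-z_0$.
Every $f_i(z_0+x_a)$ is monic in $z_0$, so the ring embeds in $\Z[x_1,\dots,x_c]((z_0^{-1}))$.
Taking the coefficient of $z_0^0$ gives a $\Z[x_1,\dots,x_c]$-linear retraction
\[
\operatorname{ct}\colon R^{\otimes(c+1)}\rightarrow\Z[x_1,\dots,x_c].
\]
It maps $R^{\otimes(I\cup\{0\})}$ into $\Z[x_a\mid a\in I]$.
For an object $\sigma$ of $\cC$ put
\[
F_\sigma=M(B_\sigma)\otimes R^{\otimes(I_\sigma\cup\{0\})},\qquad A_\sigma=(I_\sigma\cup\{0\})\times B_\sigma.
\]
The factor $(a,b)$ of $T^{A_\sigma}$ acts on the $a$th copy of $R$.
Let $\phi_\sigma\colon F_\sigma\rightarrow U$ be the composition of $\operatorname{id}\otimes\operatorname{ct}$ with $m\otimes x^w\mapsto\phi_{\sigma,w}(m)$.
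For $\alpha\colon\sigma\rightarrow\tau$ let $\alpha_*\colon F_\sigma\rightarrow F_\tau$ be the inclusion followed by multiplication with $x^{w_\alpha}$.
This map is $T^{A_\sigma}$-equivariant, and Definition~\ref{def:diagram}(3) gives
\begin{equation}\label{eq:compatible}
\phi_\tau\circ\alpha_*=p_\alpha\phi_\sigma.
\end{equation}

Let $\varepsilon=y_1\cdots y_N\in V_{0,[N]}$.
We extend $\bj\in\cJ^{A_\sigma}$ to $\alpha_*\bj\in\cJ^{A_\tau}$ by the value $\top$.
Applying $\alpha_*$ to $F_\sigma$ and tensoring with $\varepsilon$ in the new coordinates gives homomorphisms $\alpha_*\colon G_s(F_\sigma,\bj)\rightarrow G_s(F_\tau,\alpha_*\bj)$.
Thus $\sigma\mapsto\cW_s(A_\sigma,F_\sigma)$ is a functor on $\cC$.
Let $\cW_s$ be its Grothendieck construction.
The objects of $\cW_s$ are the pairs $(\sigma,\bj)$.
A morphism $(\sigma,\bj)\rightarrow(\tau,\bj')$ is a pair $(\alpha,g)$ with $\alpha_*\bj\leq\bj'$ and $g\in G_s(F_\tau,\bj')$.
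By Proposition~\ref{prop:finite}, Lemma~\ref{lem:essential} and (H3),
\begin{equation}\label{eq:ess}
(\abs{\cW_s})_s\ \text{ is essentially $n$-finite.}
\end{equation}
There is a functor $\widehat\cC\rightarrow\cW_0$ that sends $(\sigma,w)$ to $(\sigma,(\top,\dots,\top))$ and the morphism $(\sigma,w)\rightarrow(\tau,w+w_\alpha)$ to
\begin{equation}\label{eq:lift}
\bigl(\alpha,\ m_\alpha\otimes x^{w+w_\alpha}\otimes\varepsilon\otimes\dots\otimes\varepsilon\bigr).
\end{equation}

\subsection{The module $U^+$}

For $S\subseteq[N]$ let $E[T^S]$ be the group of finitely supported maps $T^S\rightarrow E$, viewed as functions on $T^N$.
Put
\[
Q=\Bigl(\bigoplus_{\abs S\leq d}E[T^S]\Bigr)\rtimes T^N.
\]
This group embeds in $\prod_{\abs S\leq d}E\wr T^S$, and hence in a finite direct power of $\Z\wr\Z^{2n^2}$.
It acts on $\Xi=T^N\times E$: the subgroup $T^N$ translates the first coordinate, and a function $g$ acts by $(t,e)\mapsto(t,e+g(t))$.

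Let $y_j(t)$ be $1$ if $t_j=1$, and $0$ otherwise.
This turns the elements of $V_{s,J}$ into integer-valued functions on $\Xi$, and $\varepsilon$ becomes the indicator function of $\{1\}\times E$.
It also embeds $D_{[N]}$ in $Q$, since $y_Se\in E[T^S]$.
For $(J,J')\in\cJ$, the subgroup $T^{J'}\leq T^N$ centralizes $D_J$ and fixes $V_{s,J}$.
In particular $D_J\times T^{J'}\leq Q$.

Let $\mathcal A=\{0,\dots,c\}\times\{0,\dots,n\}$.
We embed $Q_b=Q^{\{0,\dots,c\}\times\{b\}}$ in $L_b$, so that $Q^{\mathcal A}\leq H$.
The group $\Map(\Xi^{\mathcal A},U)$ is a module over $Q^{\mathcal A}\times P$.
However, $Q^{\mathcal A}$ and $P$ need not commute in $H$, and we deal with this as follows.

Embed the abelian group $U$ in a divisible group $\overline U$.
Let $U^+=\Map(H,\overline U)$, with $H$ acting by right translation.
Write $h\mapsto\bar h$ for the projection $H\rightarrow P$.
We identify $U$ with a submodule of $U^+$ through $u\mapsto(h\mapsto\bar hu)$.

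By divisibility there is a homomorphism $\int\colon\Map(\Xi,\overline U)\rightarrow\overline U$ that sends the function with value $u$ on $\{t\}\times E$ and $0$ elsewhere to $u$, for all $t$ and $u$.
Iterating it in a fixed order gives $\int\colon\Map(\Xi^{\mathcal A},\overline U)\rightarrow\overline U$.
For each $b$ choose a map of sets $L_b\rtimes P_b\rightarrow Q_b$ that commutes with right multiplication by $Q_b$.
Let $\mathsf q\colon H\rightarrow Q^{\mathcal A}$ be the product of these maps, and define
\[
\Upsilon\colon\Map(\Xi^{\mathcal A},U)\rightarrow U^+,\qquad\Upsilon(\xi)(h)=\int\bar h\,\mathsf q(h)\,\xi.
\]
Call $\xi$ \emph{$\sigma$-special} if it is the product of a function of the coordinates in $A_\sigma$ with one factor $\varepsilon$ for each of the other coordinates.

\begin{lemma}\label{lem:upsilon}
The map $\Upsilon$ is $Q^{\mathcal A}$-equivariant and sends $u\cdot\prod_{\beta\in\mathcal A}\varepsilon$ to $u$.
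If $\xi$ is $\sigma$-special and $\alpha\colon\sigma\rightarrow\tau$ is a morphism, then $\Upsilon(p_\alpha\xi)=p_\alpha\Upsilon(\xi)$.
\end{lemma}
\begin{proof}
Equivariance follows from $\mathsf q(hq)=\mathsf q(h)q$.
The $Q$-translates of $\varepsilon$ are the indicator functions of the sets $\{t\}\times E$, which gives the second claim.
It also shows that for $\sigma$-special $\xi$ the integral does not depend on the components of $\mathsf q(h)$ outside $A_\sigma$.
By Definition~\ref{def:diagram}(2), the components of $\mathsf q(hp_\alpha)$ and $\mathsf q(h)$ in $A_\sigma$ agree.
Hence $\Upsilon(\xi)(hp_\alpha)=\Upsilon(p_\alpha\xi)(h)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}

For a point $(t_\beta,e_\beta)_{\beta}$ of $\Xi^{\mathcal A}$ let $t_\sigma\in T^{A_\sigma}$ be the element whose $\beta$th entry is the product of the $N$ coordinates of $t_\beta$.
We define
\[
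\widehat\phi_\sigma\colon F_\sigma\otimes\bigotimes_{\beta\in A_\sigma}V_{s,J_\beta}\rightarrow\Map(\Xi^{\mathcal A},U)
\]
by sending $f\otimes\bigotimes_\beta v_\beta$ to the function
\[
(t_\beta,e_\beta)_\beta\longmapsto\phi_\sigma(t_\sigma^{-1}f)\prod_{\beta\in A_\sigma}v_\beta(t_\beta,e_\beta)\prod_{\beta\notin A_\sigma}\varepsilon(t_\beta,e_\beta).
\]
The values of $\widehat\phi_\sigma$ are $\sigma$-special.
The map is equivariant for $\prod_\beta(D_{J_\beta}\times T^{J'_\beta})\leq Q^{A_\sigma}$, because $D_{J_\beta}$ does not move $t_\beta$ and $T^{J'_\beta}$ fixes $v_\beta$.
So $\Upsilon\circ\widehat\phi_\sigma$ and the inclusion $Q^{A_\sigma}\leq H$ define homomorphisms
\[
\Phi_\sigma\colon G_s(F_\sigma,\bj)\rightarrow U^+\rtimes H
\]
that are compatible with increasing $s$ and $\bj$.

Let $\alpha\colon\sigma\rightarrow\tau$.
Since $\varepsilon$ vanishes unless $t_\beta=1$, equation~\eqref{eq:compatible} yields $\widehat\phi_\tau\circ\alpha_*=p_\alpha\widehat\phi_\sigma$.
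Moreover $p_\alpha$ centralizes $Q^{A_\sigma}$ in $H$, by Definition~\ref{def:diagram}(2).
With Lemma~\ref{lem:upsilon} we obtain
\[
\Phi_\tau(\alpha_*g)=p_\alpha\Phi_\sigma(g)p_\alpha^{-1}.
\]
Therefore $(\alpha,g)\mapsto\Phi_\tau(g)p_\alpha$ defines compatible functors $\cW_s\rightarrow U^+\rtimes H$.
They send~\eqref{eq:lift} to $\phi_{\tau,w+w_\alpha}(m_\alpha)\cdot p_\alpha$.
In other words, the composition $\widehat\cC\rightarrow\cW_s\rightarrow U^+\rtimes H$ is $\gamma$ followed by the inclusion of $\Gamma$.

By Proposition~\ref{prop:machine}, the map $Y\rightarrow B(U^+\rtimes H)$ thus factors up to homotopy as
\[
Y\rightarrow\abs{\cW_0}\rightarrow\abs{\cW_s}\rightarrow B(U^+\rtimes H)
\]
for every $s$.
By~\eqref{eq:ess}, the map $Y\rightarrow\abs{\cW_s}$ is homotopic to a map into a finite subcomplex if $s$ is large.
Since $Y$ is connected, we may take this subcomplex to be connected.\qed

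\section{Embeddings into solvable groups of type $F_n$}\label{sec:final}

We use the Magnus embedding in the following form, which is a consequence of Crowell's exact sequence~\cite{Cro}.

\begin{Citation}\label{cit:magnus}
Let $\pi\colon G\rightarrow P$ be a homomorphism with kernel $N$, let $I_G$ be the augmentation ideal of $\Z G$, and let $M_\pi=\Z P\otimes_{\Z G}I_G$.
Then
\[
G\rightarrow M_\pi\rtimes P,\quad g\mapsto(1\otimes(g-1),\pi(g))
\]
is a homomorphism with kernel $[N,N]$.
The Fox derivatives turn a presentation of $G$ into a presentation of $M_\pi$.
\end{Citation}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $P_*$ and $L$ be as in Theorem~\ref{thm:base}, and put
\[
P=P'\times P_*^{n+1},\qquad H=P'\times(L\rtimes P_*)^{n+1}.
\]
That theorem gives an embedding $j\colon H\rightarrow P$ that respects the factors and is the identity on $P'$.
Let $S_n$ be the ascending HNN extension of $P_*^{n+1}$ along the restriction of $j$.
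It has derived length at most $6$ and depends only on $n$.

We view $M$ as a $\Z P$-module.
Let $U$ be the direct sum of $M$ and of all finitely presented $\Z P$-modules, one for each finite presentation.
Then $U$ is recursively presented, and $\Gamma=U\rtimes P$ contains $M\rtimes P'$.
Let $Y$ be the $n$-skeleton of a classifying space of $\Gamma$.
Theorem~\ref{thm:C} gives a finite connected complex $X$, a map $f\colon Y\rightarrow X$ and a homomorphism $\psi\colon\pi_1(X)\rightarrow U^+\rtimes H$ such that $\psi\circ f_*$ is the inclusion of $\Gamma$.

Let $\pi\colon\pi_1(X)\rightarrow P$ be the composition of $\psi$, the projection to $H$, and $j$.
The module $M_\pi$ is finitely presented, so it embeds in $U$.
Citation~\ref{cit:magnus} therefore yields a homomorphism
\[
\theta\colon\pi_1(X)\rightarrow M_\pi\rtimes P\leq\Gamma
\]
with kernel $[N,N]$, where $N=\ker\pi$.
As $\psi(N)\leq U^+$ is abelian, we have $\ker\theta\leq\ker\psi$.
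Hence $\eta=\theta\circ f_*$ is injective.
By Lemma~\ref{lem:torus}, the ascending HNN extension $\Gamma^*$ of $\Gamma$ along $\eta$ is of type $F_n$.

The endomorphism $\eta$ maps $U$ into $U$ and induces the restriction of $j$ on $P$.
So the direct limit of $U$ along $\eta$ is an abelian normal subgroup of $\Gamma^*$, and the quotient is $P'\times S_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\mathcal U_{n,0}$ be the trivial group.
For $\ell\geq1$ put $P'=\mathcal U_{n,\ell-1}$.
Let $M$ be the direct sum of all recursively presented $\Z P'$-modules, one for each Turing machine that enumerates a presentation.
Then $M$ is recursively presented.
Let $\mathcal U_{n,\ell}$ be the overgroup of $M\rtimes P'$ given by Theorem~\ref{thm:B}.
It is of type $F_n$, and its derived length is at most $\max(\ell+5,6)+1=\ell+6$.

Let $G$ be finitely generated, recursively presented and solvable of derived length at most $\ell$.
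The quotient of $G$ by the abelian group $N=G^{(\ell-1)}$ is again recursively presented.
By induction there is a homomorphism $\pi\colon G\rightarrow P'$ with kernel $N$.
By Citation~\ref{cit:magnus}, the module $M_\pi$ is recursively presented and
\[
G\leq M_\pi\rtimes P'\leq M\rtimes P'\leq\mathcal U_{n,\ell}.
\]

Conversely, a solvable group of type $F_n$ is finitely presented, so its finitely generated subgroups are solvable and recursively presented.
\end{proof}

\end{document}
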